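\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\blk}{\mathsf{b}}
\newcommand{\IKL}{I_{\mathrm{KL}}}
\newcommand{\Hin}{H^{\mathrm{in}}}
\newcommand{\Hout}{H^{\mathrm{out}}}
\newcommand{\Yin}{Y_{\mathrm{hole}}}
\newcommand{\tO}{\widetilde{\Omega}}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Pf}{Pf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
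\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{A Sharp Phase Transition for Gaussian Spin Synchronization\\ on the Square Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Independent uniform spins are placed on $\ZZ^2$, and the product of the two spins on each edge is
observed in Gaussian noise. The posterior is the Gaussian random-bond Ising model on the Nishimori
line. We prove that its phase transition is sharp: at every signal-to-noise ratio below the weak
recovery threshold, the information that all the spins at distance $n$ carry about the spin at the
origin is exponentially small in $n$. Information-percolation bounds give this decay only below an
explicit constant that is not expected to be the threshold. It follows that the model has no
intermediate phase, and that the planar Ising model with Gaussian couplings has exponentially
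decaying ferromagnetic correlations at all temperatures once the disorder exceeds its Nishimori
critical value. The proof uses no positive association. It rests on a sharp-threshold theorem for
the Chi-squared information between two sets, and on a bound for the information supplied by a
boundary condition.
\end{abstract}

\section{Introduction}
{\bf The model.} Let $(X_v)_{v\in\ZZ^2}$ be independent uniform signs. For each edge $e=(u,v)$ of
the square lattice we observe
$$Y^\lambda_e=\lambda X_uX_v+\sqrt\lambda\,Z_e,$$
where the $Z_e$ are independent standard Gaussians and $\lambda>0$ is the signal-to-noise ratio
(SNR). Relative to the true spins, the posterior is an Ising model with independent
$\cN(\lambda,\lambda)$ couplings. This is the Nishimori line of the Gaussian random-bond Ising model
\cite{nishimori}. We measure information by the Chi-squared mutual information $I_2$. For a set $S$
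of vertices it is given by $I_2(X_u;X_S\mid Y^\lambda)=\EE\big[\EE[X_u\mid X_S,Y^\lambda]^2\big]$.\\

\noindent
{\bf The problem.} We say that \emph{weak recovery} holds at $\lambda$ if
$\inf_{u,v}I_2(X_u;X_v\mid Y^\lambda)>0$. Let $\lambda_c$ be the infimum of such $\lambda$. It is
finite \cite{grids} and positive \cite{abbeboix,pw}. Write $\partial\Lambda_n$ for the boundary of
the box of radius $n$, and put
\begin{equation}\label{eq:theta}
\theta_n(\lambda)=I_2(X_0;X_{\partial\Lambda_n}\mid Y^\lambda).
\end{equation}
The transition is \emph{sharp} if $\theta_n(\lambda)$ decays exponentially for every
$\lambda<\lambda_c$. Otherwise there is an interval of SNRs on which weak recovery fails but
information decays slowly, or not at all. Such an interval is expected when $\ZZ_2$ is replaced by
$\ZZ_q$ with $q\ge5$ and clock noise (see \cite{clock}), so the question depends on the alphabet. As
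far as we know, sharpness on the Nishimori line has been open for the nearest-neighbor model in every
dimension $d\ge2$, for both Gaussian and $\pm J$ couplings.\\

\noindent
{\bf Known techniques.} Four lines of work are close to ours.
\begin{itemize}
\item (i) {\bf Comparing with percolation.} Abbe and Boix \cite{abbeboix} and Polyanskiy and Wu
\cite{pw} bound the information between spins by a connection probability in bond percolation,
improving on \cite{grids}. Here the bound of \cite{abbeboix} gives exponential decay when
$\EE\tanh^2(\lambda+\sqrt\lambda Z)<1/2$, that is, for $\lambda$ below about $0.85$. Simulations put
$\lambda_c$ near $1.04$ \cite{php}.

\item (ii) {\bf Using positivity.} Sharpness is known for Bernoulli percolation \cite{menshikov,ab},
for Ising ferromagnets \cite{abf} and for random-cluster models with $q\ge1$ \cite{drt}. These proofs
use correlation inequalities or positive graphical representations, which frustration destroys.

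\item (iii) {\bf Using free fermions.} Boundary correlations of planar Ising models are Pfaffians,
whatever the signs of the couplings \cite{gbk,adtw}. Read and Ludwig \cite{readludwig} used the
fermionic structure to argue that the random-bond model has no metallic phase. Their argument does
not give exponential decay.

\item (iv) {\bf Using convexity in the disorder.} The log-partition function is convex in the
couplings, so Gaussian disorder stays strongly log-concave when one conditions on a sample of the
spins. Recent work on mean-field spin glasses exploits this through the Brascamp--Lieb inequality
\cite{boursier,chi}. We use the same observation with two samples.
\end{itemize}

{\bf This paper.} We prove that
\begin{equation}\label{eq:main}
\theta_n(\lambda)\le Ce^{-cn}\quad\text{for every }\lambda<\lambda_c\qquad\text{\bf (main result)}.
\end{equation}
We treat the Chi-squared information between two sets as a crossing probability and argue with it
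directly. Two steps carry most of the proof.
\begin{itemize}
\item {\bf A sharp threshold for information.} The posterior correlation between two sets is not a
Boolean function of the noise, so small influences do not force a sharp threshold as they do in
\cite{kkl}. We prove a threshold by another route. A function of the noise can be estimated from the
observations whenever its gradient can (Lemma~\ref{lem:gradient}). We use this to show that a slowly
varying posterior correlation would almost always be close to $0$ or $\pm1$, and Gaussian
isoperimetry rules that out.

\item {\bf Alternating arms on a parabola.} In an intermediate phase, a small bump on the boundary of
a half-plane would typically be synchronized with distant spins. A small notch would separate the two
halves of the boundary. On a parabolic boundary every short arc is both a bump and a notch for its own
tangent half-plane. This gives many alternating arms in one domain, as in Zhang's argument
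\cite[Section~11.3]{grimmett}. A boundary condition at distance $n$ would then supply order $\log^3n$
bits, whereas $O(\log^2n)$ bits and a slightly higher SNR suffice to replace it.
\end{itemize}

\section{Model}\label{sec:model}
Distances are in the sup norm, $\Lambda_n=\{v:|v|\le n\}$ and $\partial\Lambda_n=\{v:|v|=n\}$. A set
of vertices is identified with the subgraph it induces, and $A^k$ is the set of vertices within
distance $k$ of $A$. We write $\mmse(G\mid\cF)=\EE\Var(G\mid\cF)$, and $\IKL$ for Shannon mutual
information in nats. Positive constants $c,C$ may change from line to line. They depend only on the
SNRs that are held fixed.

\begin{definition}[Observations at all SNRs]
For $e=(u,v)$ put $X_e=X_uX_v$. Let $(J^t_e)_{t\ge0}$ be independent Brownian motions with drift $1$,
started at $0$ and independent of $X$. Put $Y^t_e=X_eJ^t_e$. For a subgraph $D$, let $\cY^t_D$ be the
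$\sigma$-field generated by the $Y^s_e$ with $s\le t$ and $e\in E(D)$.
\end{definition}
Each $Y^t$ has the law described in the introduction, and is a sufficient statistic for $X$ among the
observations up to time $t$. We write $[X_A]$ for the spins on $A$ up to a global sign. To
\emph{wire} $A$ is to reveal $[X_A]$.

\begin{definition}[Information between wired sets]\label{def:wired}
Let $D$ be a finite subgraph of $\ZZ^2$, and let $A\ni a$ and $B\ni b$ be disjoint finite sets of
vertices. With $W=X_aX_b$ and $\cF=\sigma(\cY^t_D,[X_A],[X_B])$, put
$$m=W\,\EE[W\mid\cF],\qquad q_t(A,B;D)=\EE m^2=\EE m,\qquad \rho_t(A,B;D)=\EE|m|.$$
\end{definition}
Thus $q$ is the Chi-squared information about $W$, the best guess of $W$ fails with probability
$(1-\rho)/2$, and $\rho^2\le q\le\rho$. Also $\theta_n(t)=q_t(0,\partial\Lambda_n;\Lambda_n)$. By
Bayes' rule, $m=\langle\sigma_a\sigma_b\rangle$ in the Ising model with weight
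$\exp\sum_{e\in E(D)}J^t_e\sigma_e$ in which $A$ and $B$ are each contracted to a vertex. In
particular $m$ is a smooth function of $J^t$ alone, and it does not depend on the choice of $a,b$.

\begin{lemma}\label{lem:basic}\leavevmode
\begin{enumerate}
\item Increasing $t,A,B,D$ can only increase $q$ and $\rho$. The increment of $q$ equals the mean
square increment of $m$. Edges inside $A$ or inside $B$ play no role.
\item If $S$ is disjoint from $A\cup B$ and meets every path of $D$ from $A$ to $B$, then
$q_t(A,B;D)\le q_t(A,S;D)\,q_t(S,B;D)$, with equality if $|S|=1$. The same holds for $\rho$.
\item $\partial_tq=\EE|\nabla m|^2$, where the gradient is taken in $J^t$.
\item Reversing the couplings on all edges at a vertex outside $A\cup B$ does not change $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 is the martingale property of $\EE[W\mid\cF]$. For part 2, wire $S$. It becomes a cut vertex,
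so $m$ is a product of two independent factors. For part 3, the filtering equation says that
$\EE[W\mid\cF]$ has quadratic variation $\sum_e\Cov(W,X_e\mid\cF)^2\,dt$, and
$\Cov(W,X_e\mid\cF)=\pm\partial_em$. Part 4 is a change of the spin variable at that vertex.
\end{proof}

\begin{definition}[Replicas and clusters]
On a finite graph $D$, a replica $X'$ is a conditionally independent sample from the posterior given
$Y^t_D$. The color of $v$ is $\tau_v=X_vX'_v$. A cluster is a maximal connected set of one color. To
flip a cluster is to reverse both $X$ and $X'$ on it. If some sets are wired, the replica is drawn
given this extra information, and clusters are taken in the contracted graph.
\end{definition}
Let $\varphi$ be the density of independent $\cN(0,t)$ variables on the edges. Let $\cZ(y)$ be
proportional to $\sum_\sigma\exp\sum_ey_e\sigma_e$, normalized so that $Y^t$ has density $\varphi\cZ$.
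The \emph{replica triple} $(X,X',Y^t)$ has density proportional to
\begin{equation}\label{eq:triple}
\varphi(y)\exp\Big(\sum_ey_e(x_e+x'_e)\Big)\Big/\cZ(y).
\end{equation}
In particular $(J^t,\tau)$ is independent of $X$. The next lemma is the classical cluster move of
\cite{vdberg,houdayer}. It holds with or without wired sets.

\begin{lemma}\label{lem:flip}
Flipping a family of clusters chosen as a function of $\tau$ preserves the law of the replica triple.
Consequently $\PP(\text{no cluster meets both $A$ and $B$})\le1-q_t(A,B;D)$.
\end{lemma}
\begin{proof}
On an edge leaving a cluster we have $x_e+x'_e=0$. So the flip is an involution that preserves $\tau$
and the density. If no cluster meets both sets, flip all clusters that meet $A$. This reverses $W$ and
preserves $Y^t,[X_A],[X_B]$. The event therefore has probability at most twice the error probability
of the best guess of $W$.
\end{proof}

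\section{Main Results}
\subsection{Sharpness}
\begin{theorem}\label{thm:main}
For every $0<\lambda<\lambda_c$ there are $c,C>0$ such that $\theta_n(\lambda)\le Ce^{-cn}$ for all $n$.
\end{theorem}
Call $\lambda_0>0$ \emph{slow} if $\theta_n(\lambda_0)$ satisfies no such bound. The theorem follows
from four propositions. The first three describe SNRs at or above a slow value. The fourth is a
criterion for weak recovery.

\subsection{Lower bounds and boundary conditions}
A \emph{screen of size $n$} is either the annulus $H=\Lambda_{3n}\setminus\Lambda_{n-1}$ or its upper
half $H=(\Lambda_{3n}\setminus\Lambda_{n-1})\cap\{y\ge0\}$. Put $\Hin=H\cap\partial\Lambda_n$ and
$\Hout=H\cap\partial\Lambda_{3n}$. For a replica triple on the graph $H$, with nothing wired, let
$\cE$ be the event that some cluster meets every path of $H$ from $\Hin$ to $\Hout$.

\begin{proposition}\label{prop:lower}
Let $\lambda_0$ be slow. There is $C$ such that for all $t\ge\lambda_0$ and $n\ge3$:
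\begin{enumerate}
\item $q_t\big(0,\partial\Lambda_n;\Lambda_n\cap\{y\ge sx-1\}\big)\ge n^{-C}$ for every slope $|s|\le1/100$;
\item $\PP(\cE)\ge\exp(-C\log^2n)$ at SNR $t$, for both screens of size $n$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:replace}
Let $\lambda_0$ be slow, fix $\lambda'>\lambda_0$, and let $\lambda_0\le t<t+\eps\le\lambda'$. Let
$H$ be a screen of size $n\ge3$, and put $\Omega=(Y^t_H,[X_{\Hout}])$. There is a random variable
$\tO$, generated from $(X_H,Y^{t+\eps}_H)$ and independent randomness, with the following property. If
$Z$ is conditionally independent of $(X_H,\cY_H^{t+\eps})$ given $X_{\Hin}$, then
$$(Z,\tO)\overset{d}{=}(Z,\Omega)\qquad\text{and}\qquad
\IKL(Z;\tO\mid Y^{t+\eps}_H)\le C\eps^{-1}\log^2n .$$
\end{proposition}
We apply this with $Z$ consisting of spins and observations in the hole of the screen. The idea of
paying for a conditioning by a small change of parameter appears, for Bernoulli percolation, in
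\cite{vanneuville}.

\subsection{Sharp threshold and finite-size criterion}
Throughout, $g_k=(\log k)^{1/50}$.

\begin{proposition}\label{prop:threshold}
Let $\lambda_0$ be slow and fix $\lambda_0\le\lambda<\lambda'$. For all large $k$, the following holds
for all finite $D,A,B$ with $A$ and $B$ at distance at least $4k$:
$$q_\lambda(A,B;D)\ge e^{-g_k}\quad\Longrightarrow\quad q_{\lambda'}(A^k,B^k;D^k)\ge1-e^{-g_k}.$$
\end{proposition}

For a slope $s$, put $P_s=\{(x,y):y\ge\lfloor sx\rfloor\}$ and
$F_s[a,b]=\{(x,\lfloor sx\rfloor):a\le x\le b\}$.

\begin{proposition}\label{prop:criterion}
There is an absolute constant $\delta_0>0$ with the following property. Let $2\le M\le k\le R$ be
integers, and let $s\in\frac1M\ZZ$ with $|s|\le1/100$. If
$$1-q_t\big(F_s[-R,-k],F_s[k,R];P_s\cap\Lambda_R\big)\le\delta_0(k/R)^2,$$
then weak recovery holds at $t$.
\end{proposition}

\section{Applications}
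\subsection{Equality of thresholds}
\begin{corollary}
Each of the following properties holds for $\lambda<\lambda_c$ and fails for $\lambda>\lambda_c$:
\begin{enumerate}
\item $I_2(X_0;X_v\mid Y^\lambda)$ decays exponentially in $|v|$;
\item the susceptibility $\sum_vI_2(X_0;X_v\mid Y^\lambda)$ is finite;
\item the spontaneous magnetization $\lim_n\theta_n(\lambda)$ vanishes.
\end{enumerate}
\end{corollary}
\begin{proof}
We have $I_2(X_0;X_v\mid Y^\lambda)\le\theta_{|v|}(\lambda)$. Apply Theorem~\ref{thm:main} below
$\lambda_c$, and the definition of $\lambda_c$ above it.
\end{proof}

\subsection{The random-bond Ising model at all temperatures}
Let $\langle\cdot\rangle^+_{n,\beta}$ be the Ising measure on $\Lambda_n$ with plus boundary
condition, independent $\cN(\mu,1)$ couplings and inverse temperature $\beta$.
\begin{corollary}
If $0<\mu<\sqrt{\lambda_c}$, then $|\EE\langle\sigma_0\rangle^+_{n,\beta}|\le Ce^{-cn}$, uniformly in
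$\beta\in[0,\infty]$.
\end{corollary}
\begin{proof}
We use Nishimori's gauge argument \cite{nishimori}. Take $\lambda=\mu^2$ and couplings
$J^\lambda/\mu$. Then $\langle\sigma_0\rangle^+_{n,\beta}=X_0\widehat X$, where $\widehat X\in[-1,1]$
is a function of $Y^\lambda$ and $X_{\partial\Lambda_n}$. By Cauchy--Schwarz,
$|\EE X_0\widehat X|\le\theta_n(\lambda)^{1/2}$.
\end{proof}
The constant $\sqrt{\lambda_c}$ cannot be increased, as the choice $\beta=\mu$ shows.

\section{Limitations and future directions}
The theorem does not locate $\lambda_c$, and it says nothing at $\lambda=\lambda_c$. It also leaves
open the binary symmetric channel, that is, the $\pm J$ model. Gaussian noise is essential to our
proofs of Propositions~\ref{prop:replace} and~\ref{prop:threshold}. In particular, we do not know a
discrete substitute for Lemma~\ref{lem:gradient}. Dimensions $d\ge3$ remain open as well, since
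Propositions~\ref{prop:lower} and~\ref{prop:criterion} rely on planarity.

\section{Proofs of Theorem \ref{thm:main} and Propositions \ref{prop:lower}--\ref{prop:criterion}}
We first deduce the theorem from the propositions, and then prove them in order.

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that some $\lambda_0<\lambda_c$ is slow, and fix
$\lambda_0<\lambda_1<\lambda_2<\lambda_3<\lambda_c$. Let $T$ be a large integer, and put
$$N=\lceil\log T\rceil^3,\qquad M=1000N,\qquad \Gamma=5M^2,\qquad s_j=-j/M\quad(1\le j\le2N).$$

\paragraph{(1) Choice of a scale.}
Let $\alpha_j(k)=q_{\lambda_0}\big(\Lambda_k,\partial\Lambda_{\Gamma k};\Lambda_{\Gamma k}\cap\{y\ge s_jx-1\}\big)$
and $L=\lfloor\log T/\log\Gamma\rfloor$. Lemma~\ref{lem:basic} and Proposition~\ref{prop:lower}(1) give
$\prod_{i=0}^{L-1}\alpha_j(T\Gamma^i)\ge T^{-C}$ for each $j$. So for some $k=T\Gamma^i$ with $i<L$,
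the average of $\log(1/\alpha_j(k))$ over the $N$ odd indices $j$ is at most $C\log\Gamma$. Fix this
$k$. Since $\log\Gamma=O(\log\log T)=o(g_k)$, at least $N/2$ odd indices satisfy
$\alpha_j(k)\ge e^{-g_k}$. Call them \emph{good}.

\paragraph{(2) The domain.}
Put $n=M^2k\le T^2$ and $p(x)=n/2-x^2/(200n)$. Define an obstacle, its upper surface, and a domain by
\begin{gather*}
\cO=\{(x,y):0\le x\le n/2,\ 0\le y<\lfloor p(x)\rfloor\},\qquad
\Sigma=\{(x,\lfloor p(x)\rfloor):0\le x\le n/2\},\\
D=(\Lambda_{3n}\cap\{y\ge0\})\setminus\cO .
\end{gather*}
Let $H\subset D$ be the half-annulus of size $n$. Put $x_j=100Mkj\le n/5$. The tangent line $p_j$ to
$p$ at $x_j$ has slope $s_j$, and
\begin{equation}\label{eq:sag}
p_j(x)-p(x)=\frac{k}{200}\Big(\frac{x-x_j}{Mk}\Big)^2 .
\end{equation}
The point $z_j=(x_j,p(x_j)-3k)$ belongs to $\ZZ^2$. Define subsets of the surface by
$$A_j=\Sigma\cap\{|x-x_j|\le40Mk\},\qquad \Sigma_j^\pm=\Sigma\cap\{\pm(x-x_j)\ge50Mk\}.$$

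\paragraph{(3) Good arcs are synchronized with the outer boundary.}
We claim that
\begin{equation}\label{eq:primal}
q_{\lambda_1}(A_j,\Hout;D)\ge1-e^{-g_k}\qquad\text{for every good }j.
\end{equation}
Apply Proposition~\ref{prop:threshold} to $\alpha_j(k)$ and translate by $z_j$. At SNR $\lambda_1$ we
get information at least $1-e^{-g_k}$ between $z_j+\Lambda_{2k}$ and a set outside $\Lambda_{3n}$. The
graph used lies in the half-plane $\Pi=\{y\ge p_j(x)-5k\}$.

Enlarge the first wired set by adding $(\cO\cap\Pi)\cup A_j$, and note that
$z_j+\Lambda_{2k}\subset\cO$. By \eqref{eq:sag}, the cap $\cO\cap\Pi$ lies in $\{|x-x_j|\le32Mk\}$.
Hence every edge of $\Pi$ that touches $\cO$ is now inside the first wired set. Enlarge the second set
by adding all vertices of the graph outside $\Lambda_{3n-1}$. The edges that still play a role belong
to $D$, because $\Pi\cap\Lambda_{3n}\subset\{y\ge0\}$. They meet the wired sets only in $A_j$ and
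$\Hout$. Lemma~\ref{lem:basic}(1) gives \eqref{eq:primal}.

\paragraph{(4) The two sides of an arc are not synchronized.}
We claim that
\begin{equation}\label{eq:dual}
q_{\lambda_2}(\Sigma_j^-,\Sigma_j^+;D)<e^{-g_k}\qquad\text{for every }j.
\end{equation}
Otherwise Proposition~\ref{prop:threshold} gives
$q_{\lambda_3}((\Sigma^-_j)^k,(\Sigma^+_j)^k;D^k)\ge1-e^{-g_k}$. Move the origin to $z_j$ and put
$R=5n$, so that $D^k\subset\Lambda_R$. By \eqref{eq:sag}, the set $(\Sigma_j^\pm)^k$ lies in
$$\{\pm x\ge k,\ y\le\lfloor s_jx\rfloor\}\cap\Lambda_R .$$
Enlarge the two wired sets to these regions. The graph $D^k$ has no vertex with $|x|<k$ and
$y\le\lfloor s_jx\rfloor$, since $z_j$ lies $3k$ below the surface of the obstacle. So all edges that
still play a role belong to $P_{s_j}$, and
$$q_{\lambda_3}\big(F_{s_j}[-R,-k],F_{s_j}[k,R];P_{s_j}\cap\Lambda_R\big)\ge1-e^{-g_k}.$$
For large $T$ we have $e^{-g_k}\le\delta_0\Gamma^{-2}=\delta_0(k/R)^2$.
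Proposition~\ref{prop:criterion} then gives weak recovery at $\lambda_3<\lambda_c$, which is
impossible. This proves \eqref{eq:dual}.

\paragraph{(5) Counting bits.}
List the good arcs $A_j$ from left to right as $B_1,\dots,B_{N'}$, where $N'\ge N/2$. Choose
$b_i\in B_i$ and put $W_i=X_{b_1}X_{b_i}$. Let $\Yin$ be the restriction of $Y^{\lambda_1}$ to
$E(D)\setminus E(H)$, and let $Z=(X_\Sigma,\Yin)$. Take $\tO$ from Proposition~\ref{prop:replace} with
$t=\lambda_1$ and $t+\eps=\lambda_2$. For $i\ge2$ put
$$\cF_i=\sigma\big(Y_H^{\lambda_2},\Yin,X_{B_1},\dots,X_{B_{i-1}},[X_{B_i}]\big).$$

For some even $j$ we have $B_1,\dots,B_{i-1}\subset\Sigma_j^-$ and $B_i\subset\Sigma^+_j$. By
\eqref{eq:dual} and the global sign symmetry, the entropy of $W_i$ given $\cF_i$ is $\log2-o(1)$ as
$T\to\infty$, uniformly in $i$.

By \eqref{eq:primal} for $B_1$ and $B_i$, one can guess $W_i$ from
$(\Omega,\Yin,[X_{B_1}],[X_{B_i}])$ with error probability at most $e^{-g_k}$. The same is true with
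$\tO$ in place of $\Omega$. So the entropy of $W_i$ given $\cF_i$ and $\tO$ is $o(1)$.

The $\cF_i$ increase, and $W_i$ is $\cF_{i+1}$-measurable. The chain rule gives
$$(N'-1)(\log2-o(1))\le\sum_{i\ge2}\IKL(W_i;\tO\mid\cF_i)\le\IKL(Z;\tO\mid Y^{\lambda_2}_H)\le C\log^2T.$$
Since $N'\ge\frac12\log^3T$, this fails for large $T$. \qed

\subsection{Proof of Proposition \ref{prop:lower}}
By monotonicity, it suffices to prove the lower bounds on $q$ and $\rho$ below at SNR $\lambda_0$. Let
$\chi(w,h)$ be the value of $\rho$ between the left and right sides of $[0,w]\times[0,h]$, and put
$\chi_w=\chi(w,3w)$.

\paragraph{(1) Crossings of rectangles.}
We first show that
\begin{equation}\label{eq:strip}
\chi(w,h)\le Ch^2w^2\chi_w\qquad(w,h\ge1).
\end{equation}
By Lemma~\ref{lem:arcs}, it suffices to show that $\rho(a,b)\le Cw^2\chi_w$ for $a,b$ on opposite
sides of an arbitrarily tall strip of width $w$. If their heights differ by at least $w$, wiring gives
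$\rho(a,b)\le\chi(w,w)\le\chi_w$.

Otherwise $a,b$ lie in a $w\times w$ square $Q_0$. Let $Q_+$ and $Q_-$ be the adjacent squares above
and below it. Replace the spins on the top side of $Q_+$ by those of a replica drawn given $Y_{Q_+}$.
By Lemma~\ref{lem:arcs}, this changes the joint law of the top spins, the bottom spins and $Y_{Q_+}$
by at most $(w+1)^2\chi_w$ in total variation. Everything above $Q_+$ is generated from the top spins,
and everything below it from the bottom spins. So the observations above $Q_+$ can be simulated from
$Y_{Q_+}$ with this error. The same applies below $Q_-$. Hence
$$\rho(a,b)\le\rho(a,b;Q_-\cup Q_0\cup Q_+)+4(w+1)^2\chi_w\le Cw^2\chi_w,$$
which proves \eqref{eq:strip}.

Lemma~\ref{lem:basic}(2) and \eqref{eq:strip} give $\chi_{2w}\le\chi(w,6w)^2\le Cw^8\chi_w^2$. So
$u_w=C_0w^8\chi_w$ satisfies $u_{2w}\le u_w^2$ for a suitable constant $C_0\ge1$. Suppose that
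$u_w\le1/e$ for some $w$. Then $\chi_{2^iw}\le\exp(-2^i)$ for all $i$. For $n\ge w$, choose $i$ with
$n/2<2^iw\le n$. Lemma~\ref{lem:simon} and \eqref{eq:strip} give
$$\theta_n\le\sum_{v\in\partial\Lambda_n}\rho(0,v;\Lambda_n)\le8n\,\chi(2^iw,2n)\le Cn^5e^{-n/(2w)}.$$
This is impossible because $\lambda_0$ is slow. Therefore
\begin{equation}\label{eq:poly}
\chi_w\ge cw^{-8}\qquad\text{for all }w\ge1.
\end{equation}

\paragraph{(2) Tilted half-planes.}
Let $w=2n$, and apply \eqref{eq:poly} to the bottom and top of $[0,3w]\times[0,w]$. Wire everything on
or below the staircase $\{(x,\lfloor sx+w/4\rfloor)\}$. Let $Q$ be the part of the rectangle on or
above the staircase. By Lemma~\ref{lem:arcs}, there are $a$ on the staircase and $b$ on the top side
with $\rho(a,b;Q)\ge cw^{-10}$. We have $|a-b|>n$ and $Q-a\subset\{y\ge sx-1\}$. Part 1 of the
proposition follows from Lemma~\ref{lem:basic}.

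\paragraph{(3) Thin links.}
By \eqref{eq:poly} and Lemma~\ref{lem:arcs}, some two points on the left and right sides of
$[0,w]\times[0,3w]$ have $\rho\ge cw^{-10}$. Join this rectangle to its mirror image by one edge at the
height of the right point, and add one or two edges at each end. For each $\ell\ge1$ this gives a graph
in which $\rho((0,0),(\ell,0))\ge(2\ell)^{-C}$, and whose other vertices lie in
$(0,\ell)\times[-3\ell,3\ell]$. For $\ell\le4$ use a straight path.

Any interval $[0,L]$ with $L\ge2$ splits into $O(\log L)$ integer intervals, each of length $1$ or of
length at most $1/30$ of its distance to $\{0,L\}$. Put the corresponding graphs in series. We get a
\emph{link} from $(0,0)$ to $(L,0)$ inside $\{|y|\le\min(x,L-x)/10\}$, with $\rho\ge\exp(-C\log^2L)$.

\paragraph{(4) Screens.}
We now work at SNR $t$. In the half-annulus, three links in series join $a=(-2n,0)$ to $b=(2n,0)$
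through $(-2n,2n)$ and $(2n,2n)$. Flip $X$ and $X'$ on the cluster of $a$ when it does not contain $b$.
This shows that $|\EE[X_aX_b\mid Y]|$ is at most the conditional probability that $a,b$ share a
cluster. That event implies $\cE$, so $\PP(\cE)\ge\rho(a,b;H)\ge\exp(-C\log^2n)$.

In the annulus, join the four points $(\pm2n,\pm2n)$ cyclically by links. For each link take the best
guess of the product of its end spins from its own observations. Let $\Theta(Y)$ be the product of the
four guesses. The links are edge-disjoint, so $\EE\Theta\ge\exp(-C\log^2n)$.

Consider a dual path from the hole to the exterior, and reverse $y$ on the edges it crosses. Any two
such operations differ by reversing $y$ on a cut, which changes neither $\Theta$ nor $\cZ$. So each of
them turns $\Theta$ into $-\Theta$, and exchanges $\cZ$ with one and the same function $\cZ^*$. If
$\cE$ fails, no monochromatic circuit surrounds the hole. By planar duality, some dual path as above
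crosses only edges with $x_e+x_e'=0$. Fix $(x,x')$ and reverse $y$ along this path in
\eqref{eq:triple}. This gives $\EE[\mathbf 1_{\cE^c}\Theta\cZ/(\cZ+\cZ^*)]=0$. Therefore
$$\PP(\cE)\ge\EE\frac{\Theta\cZ}{\cZ+\cZ^*}=\int\frac{\varphi\,\Theta\,\cZ^2}{\cZ+\cZ^*}
=\frac12\int\varphi\,\Theta\,(\cZ-\cZ^*)=\EE\Theta ,$$
which proves part 2. \qed

\subsection{Proof of Proposition \ref{prop:replace}}
All variables in this proof live on $H$. Put $t'=t+\eps/2$, and let $\kappa=\PP(\cE)$ at SNR $t'$. Let
$\gamma$ be the law of $J^{t'}$, and let $\nu$ be its law given $\cE$. Since $d\nu/d\gamma\le1/\kappa$,
Talagrand's inequality (G2) gives a coupling $\pi$ of $\gamma$ and $\nu$ with mean square distance at
most $2t'\log(1/\kappa)$. We build $\tO$ in three steps.
\begin{enumerate}
\item Given the actual $J^{t'}$, draw $\tilde J\sim\nu$ according to $\pi$, and put
$\tilde Y_e=X_e\tilde J_e$. Draw $X'$ given $(X,\tilde Y)$ so that $(X,X',\tilde Y)$ is a replica
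triple conditioned on $\cE$.
\item Choose, as a function of $\tau$, a cluster that witnesses $\cE$. Call its color $\eta$. Flip all
clusters of color $-\eta$ that meet $\Hout$. None of them meets $\Hin$. So $X$ becomes a configuration
$\hat X$ that equals $X$ on $\Hin$ and $\eta X'$ on $\Hout$. By Lemma~\ref{lem:flip}, $\hat X$ is
uniform, and $\hat J_e=\hat X_e\tilde Y_e$ has law $\nu$ and is independent of $\hat X$.
\item Given $\hat J$, draw $J^\circ\sim\gamma$ according to $\pi$. Put
$Y^\circ_e=(t/t')\hat X_eJ^\circ_e+\xi_e$, with independent $\xi_e\sim\cN(0,t\eps/(2t'))$.
\end{enumerate}
Let $\tO=(Y^\circ,[\hat X_{\Hout}])=(Y^\circ,[X'_{\Hout}])$. The pair $(\hat X,Y^\circ)$ has the law of
$(X,Y^t)$. Hence $(X_{\Hin},\tO)$ has the law of $(X_{\Hin},\Omega)$.

Let $Q$ be the law of $(X,X',\tilde Y,Y^{t+\eps},Y^\circ)$. Let $P$ be the law obtained by taking
instead $\tilde Y=Y^{t'}$, an unconditioned replica $X'$, and $Y^\circ=(t/t')\tilde Y+\xi$. The pair
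$(X,Y^{t+\eps})$ has the same law under $P$ and $Q$. Under $P$, the pair $(Y^\circ,X')$ is independent
of $X$ given $Y^{t+\eps}$. Therefore $\IKL(X;\tO\mid Y^{t+\eps})\le D_{\mathrm{KL}}(Q\|P)$.

The first three coordinates contribute $\log(1/\kappa)$ to this divergence. Given them, the last two are
independent Gaussian vectors under $P$, with variances $\eps/2$ and $t\eps/(2t')$ per edge. Under $Q$
they are a mixture of translates of the same Gaussians. The two shifts have lengths
$|J^{t'}-\tilde J|$ and $(t/t')|J^\circ-\hat J|$. By convexity of the divergence and
Proposition~\ref{prop:lower}(2),
$$D_{\mathrm{KL}}(Q\|P)\le(1+4t'/\eps)\log(1/\kappa)\le C\eps^{-1}\log^2n .$$
Finally, redraw $\tO$ from its conditional law given $(X_H,Y_H^{t+\eps})$. Then $Z$ is independent of
$(X_H,Y^{t+\eps}_H,\tO)$ given $X_{\Hin}$, and both assertions follow. \qed

\subsection{Proof of Proposition \ref{prop:threshold}}
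We need two lemmas. The first holds on any graph.

\begin{lemma}\label{lem:gradient}
Let $D$ be a finite graph, and let $f$ be a smooth function of $J^t_D$ with bounded gradient. For all
$\eps>0$,
$$\mmse(f\mid\cY_D^{t+\eps})\le t\sum_{e\in E(D)}\mmse(X_e\,\partial_ef\mid\cY_D^{t+\eps}).$$
\end{lemma}
\begin{proof}
Let $X'$ be a replica at SNR $t+\eps$. Given $(X,X')=(x,x')$, the pair $(Y^t,Y^{t+\eps}-Y^t)$ has
density proportional to
$$\exp\Big(-\frac{|y|^2}{2t}-\frac{|z|^2}{2\eps}+\sum_e(y_e+z_e)(x_e+x_e')\Big)\Big/\cZ(y+z).$$
Since $\log\cZ$ is convex, the Brascamp--Lieb inequality (G1) gives $\Var\phi\le t\,\EE|\nabla\phi|^2$
for functions $\phi$ of $y$. The edges with $x_e\ne x'_e$ form a cut, so reversing $(y,z)$ on them
preserves the density. The function $\phi(y)=f((x_ey_e)_e)-f((x'_ey_e)_e)$ is odd under this
reversal, so it has mean zero. Thus $\EE\phi^2\le t\,\EE|\nabla\phi|^2$. Average over $(x,x')$. The
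two sides become twice the two sides of the lemma.
\end{proof}

The second lemma says that a distant boundary condition is not needed to estimate a local polynomial.

\begin{lemma}\label{lem:local}
Let $\lambda_0$ be slow, $\lambda_0\le t<t+\eps\le\lambda'$, and $1/K\le\eps\le1$. Let $e$ be an edge at
the origin, let $h$ be a polynomial of degree at most $K$ in $J^t_{\Lambda_\ell}$, and put $G=X_eh$.
For $r\ge100\ell\ge100$,
$$\mmse(G\mid\cY^{t+\eps}_{\Lambda_r})\le\mmse\big(G\mid\cY^t_{\Lambda_r},[X_{\partial\Lambda_r}]\big)
+e^{CK^2}\Big(\frac{\ell\log^2r}{r}\Big)^{1/4}\EE h^2 .$$
\end{lemma}
\begin{proof}
We first build an unbiased estimate of $G$. For each edge $e'$, write
$U_{e'}=(Y_{e'}^{t+\eps}-Y_{e'}^t)/\eps=X_{e'}(1+\eps^{-1/2}\xi_{e'})$. The $\xi_{e'}$ are standard
Gaussians, independent of $(X,J^t)$. Expand $G=X_eh((X_{e'}Y^t_{e'})_{e'})$ multilinearly in the signs
$X_{e'}$, treated as free variables, and substitute $U_{e'}$ for $X_{e'}$. The result $\hat G$ is a
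function of $Y^t$ and $U$ on $\Lambda_\ell$, and $\EE[\hat G\mid X,Y^t]=G$.

We claim that $\|\hat G\|_4\le e^{CK^2}\|h\|_2$. The variable $X_e\hat G$ is obtained from $h$ by
applying, in each coordinate $e'\ne e$, the map
$\phi\mapsto\phi+\eps^{-1/2}\xi_{e'}\phi_{\mathrm{odd}}$. In coordinate $e$ the even part replaces the
odd part. For $J\sim\cN(t,t)$ and $\deg\phi\le K$, hypercontractivity (G3) gives
$$\EE\phi(-J)^2=\EE[\phi(J)^2e^{-2J}]\le3^Ke^{2t}\,\EE\phi(J)^2 .$$
So each map has $L^2$ norm at most $e^{CK}$ on such polynomials. For $e'\neq e$ the map fixes constants
and preserves means. The components of $h$ in the Efron--Stein decomposition over the coordinates
$e'\ne e$ therefore have orthogonal images. Each component involves at most $K$ of these coordinates.
Hence $\|\hat G\|_2\le e^{CK^2}\|h\|_2$. As $X_e\hat G$ has degree at most $2K+1$ in $(J^t,\xi)$, the
claim follows from (G3).

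Let $n=\lfloor r/4\rfloor$, and let $H$ be the annulus of size $n$. Place $N\ge cr/\ell$ disjoint boxes
$z_i+\Lambda_\ell$ in $\Lambda_{n-1}$. Let $G_i,\hat G_i$ be the translates of $G,\hat G$, and let
$U^{(i)}$ be the restriction of $U$ to the $i$th box. Let $\Yin$ be the restriction of $Y^t$ to
$E(\Lambda_{3n})\setminus E(H)$. Apply Proposition~\ref{prop:replace} to
$Z=(X_{\Lambda_n},\Yin,U^{(1)},\dots,U^{(N)})$, and put
$\cF_i=\sigma(Y_H^{t+\eps},\Yin,U^{(1)},\dots,U^{(i-1)})$. By the chain rule, some $i$ satisfies
$$\iota:=\IKL(U^{(i)};\tO\mid\cF_i)\le CK\ell\log^2r/r .$$

The noise $\xi$ in the $i$th box is independent of $(X,\cF_i,\tO)$. Hence
$$\Delta:=\EE[G_i\mid\cF_i,\tO]-\EE[G_i\mid\cF_i]=\EE[\hat G_i\mid\cF_i,\tO]-\EE[\hat G_i\mid\cF_i].$$
By Pinsker's inequality, the laws of $U^{(i)}$ given $(\cF_i,\tO)$ and given $\cF_i$ can be coupled so
that the two samples differ with overall probability at most $\iota^{1/2}$. Jensen and Cauchy--Schwarz
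then give $\EE\Delta^2\le4\|\hat G\|_4^2\,\iota^{1/4}$. Since $(Z,\tO)$ has the law of $(Z,\Omega)$,
$$\mmse(G_i\mid\cY^{t+\eps}_{\Lambda_{3n}})\le\mmse(G_i\mid\cF_i,\tO)+\EE\Delta^2
\le\mmse\big(G_i\mid Y^t_{\Lambda_{3n}},[X_{\partial\Lambda_{3n}}]\big)+\EE\Delta^2 .$$
Finally, $\Lambda_{3n}\subset z_i+\Lambda_r$. Passing to the larger box can only decrease the left
side. By the Markov property it can only increase the first term on the right. Translate by $-z_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:threshold}]
Put $g=g_k$, $\eps=g^{-3}$, $K=\lceil\eps^{-3}\rceil$ and $b=\lfloor\sqrt k\rfloor$. Let $m(t,j)$ and
$q(t,j)$ be the quantities of Definition~\ref{def:wired} for $(A^j,B^j;D^j)$ at SNR $t$. Suppose that
the implication fails. Then $\psi=\log(q/(1-q))$ is increasing in both variables, and $|\psi|\le g$
for $\lambda\le t\le\lambda'$ and $0\le j\le k$.

\paragraph{(1) A window of slow variation.}
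Consider the points $(t_i,j_i)=(\lambda+3\eps i,\,Kbi)$ with $t_i\le\lambda'$. There are at least
$c/\eps$ of them, and all have $j_i\le k$. So $\psi$ increases by at most $Cg\eps$ between some two
consecutive points $(t_i,j_i)$ and $(t_{i+1},j_{i+1})$. By the mean value theorem there is $t$ with
$t+\eps\in[t_{i+1}-\eps,t_{i+1}]$ and $\partial_t\psi(t+\eps,j_{i+1})\le Cg$. Put
$$\bar m=m(t+\eps,j_{i+1}),\qquad v=\EE\bar m^2\,(1-\EE\bar m^2).$$
Lemma~\ref{lem:basic}(3) gives
\begin{equation}\label{eq:energy}
\EE|\nabla\bar m|^2\le Cgv .
\end{equation}

On the window $[t_i,t_{i+1}]\times[j_i,j_{i+1}]$, the function $q$ varies by at most $Cg\eps v$, and
$\Var m=q(1-q)\le2v$. Among the $K$ steps of length $b$ from $j_i$ to $j_{i+1}$, choose one, say from
$j$ to $j+b$, on which $q(t-\eps,\cdot)$ increases by at most $\eps^2v$. Define two functions of $J^t$:
$$f_1=\EE[m(t-\eps,j)\mid J^t],\qquad f_2=\EE[m(t-\eps,j+b)\mid J^t].$$
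As $m(t,j)$ is a function of $J^t$, we have $\|f_1-m(t,j)\|_2\le\|m(t-\eps,j)-m(t,j)\|_2$. So
Lemma~\ref{lem:basic}(1) gives
\begin{equation}\label{eq:close}
\EE(f_1-\bar m)^2\le Cg\eps v .
\end{equation}

\begin{claim}\label{claim:estimable}
$\mmse(f_1\mid\cY^{t+\eps}_{D^{j+b}})\le C\eps v$.
\end{claim}

\paragraph{(2) The claim gives a contradiction.}
Let $\cF$ be the $\sigma$-field that defines $\bar m$. It contains $\cY^{t+\eps}_{D^{j+b}}$. Since
$\bar m=W\EE[W\mid\cF]$, the claim and \eqref{eq:close} give
$$V:=\EE[\bar m^2(1-\bar m^2)]=\mmse(\bar m\mid\cF)\le Cg\eps v .$$
Let $\phi(u)=1-(1-u)^{3/2}$. For $u,u'\in[0,1]$,
$$u(1-u')\le3u(1-u)+3u'(1-u')+3|\phi(u)-\phi(u')|.$$
Indeed, the first term suffices if $u\le2/3$, the second if $u'\ge1/3$, and otherwise the third
exceeds $1$. Apply this to two independent copies of $\bar m^2$. We have
$|\nabla\phi(\bar m^2)|=3|\bar m|(1-\bar m^2)^{1/2}|\nabla\bar m|$. So (G4), Cauchy--Schwarz and
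\eqref{eq:energy} give
$$v\le6V+C\big(V\,\EE|\nabla\bar m|^2\big)^{1/2}\le Cg\sqrt\eps\,v=Cg^{-1/2}v .$$
As $v>0$, this is false for large $k$. It remains to prove the claim.

\paragraph{(3) A gap between scales.}
Let $f$ be $f_1$ or $f_2$. Write $\hat f(\alpha)$ for its coefficients in the orthonormal Hermite basis
of $J^t$. By (G5),
\begin{equation}\label{eq:spectrum}
\sum_\alpha|\alpha|^p\hat f(\alpha)^2\le C\eps^{-p}v\quad(p=1,2),\qquad
\sum_\alpha|\alpha|\big(\hat f_1(\alpha)-\hat f_2(\alpha)\big)^2\le C\eps v .
\end{equation}
Let $z_e$ be the lower or left endpoint of $e$, and let $\Gamma=\lceil e^{K^3}\rceil$. For
$\ell\in\{\Gamma,\Gamma^2,\dots,\Gamma^K\}$ put $R=\Gamma\ell$. Since $K^4=O((\log k)^{0.72})$, we have
$R<b$. Let $h_e$ be obtained from the Hermite expansion of $\partial_ef$ by deleting all terms of
degree above $K$, and all terms that involve an edge $e'$ with $\ell<|z_{e'}-z_e|\le R$. Then
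$$t\sum_e\EE(\partial_ef-h_e)^2\le\sum_\alpha\hat f(\alpha)^2\Big(\frac{|\alpha|^2}{K}
+\sum_{e,e'}\alpha_e\alpha_{e'}\mathbf 1\{\ell<|z_e-z_{e'}|\le R\}\Big).$$
The $K$ ranges $(\ell,R]$ are disjoint. By \eqref{eq:spectrum}, we can fix one $\ell$ such that, for
both choices of $f$,
\begin{equation}\label{eq:gap}
\sum_e\EE(\partial_ef-h_e)^2\le C\eps^{-2}v/K\le C\eps v .
\end{equation}

Tile $\ZZ^2$ by $R\times R$ squares. Group the edges into \emph{blocks} according to the square that
contains $z_e$. Put $r=\lfloor\eps^2R\rfloor$, and call $e$ \emph{deep} if all edges of $z_e+\Lambda_r$
lie in its block. Under a uniform shift of the tiling, an edge fails to be deep with probability at
most $C\eps^2$. By \eqref{eq:spectrum}, we can fix the shift so that, for both choices of $f$,
\begin{equation}\label{eq:shallow}
\sum_{e\text{ not deep}}\EE(\partial_ef)^2\le C\eps v .
\end{equation}

\paragraph{(4) One block at a time.}
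Call a block \emph{clean} for $f_1$ if none of its vertices is at distance exactly $j$ from $A\cup B$.
Use $j+b$ in place of $j$ for $f_2$. Since $R<b$, every block is clean for $f_1$ or for $f_2$.

If a block $\blk$ is clean for $f$, then $f$ is unchanged by reversing all couplings at any one vertex
of $\blk$. For $m$ this follows from parts 1 and 4 of Lemma~\ref{lem:basic}. It passes to $f$ because
$J^{t-\eps}$ equals $(1-\eps/t)J^t$ plus independent centered Gaussian noise.

Let $e\in\blk$ be deep and put $\Lambda=z_e+\Lambda_r$. Regard $f$ as a function of $X_\Lambda$, of
$Y^t_\Lambda$, and of the couplings $J^t$ off $E(\Lambda)$. By the invariance just noted, it depends on
$X_\Lambda$ only through $[X_{\partial\Lambda}]$. The same is then true of its derivative in $Y_e^t$,
which is $X_e\partial_ef$.

Now fix the couplings $J^t_{\blk^c}$ outside the block. Then $h_e$ is a polynomial of degree at most
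$K$ in the couplings of $z_e+\Lambda_{2\ell}$. The couplings on $\blk\setminus E(\Lambda)$ are
independent of it and of all data on $\Lambda$. Therefore
$$\mmse\big(X_eh_e\mid\cY^t_\Lambda,[X_{\partial\Lambda}],J^t_{\blk^c}\big)\le\EE(\partial_ef-h_e)^2 .$$
Apply Lemma~\ref{lem:local} given $J^t_{\blk^c}$. Here $r/\ell\ge\eps^2\Gamma/2$ and $\log r\le CK^4$, so
the factor in its error term is at most $\eps^2$. Replacing $h_e$ by $\partial_ef$, we get
$$\mmse\big(X_e\partial_ef\mid\cY_\blk^{t+\eps},J^t_{\blk^c}\big)
\le4\,\EE(\partial_ef-h_e)^2+2\eps^2\,\EE(\partial_ef)^2 .$$
If $e$ is not deep, the left side is at most $\EE(\partial_ef)^2$.

Put $\mathsf M_\blk(f)=\mmse(f\mid\cY_\blk^{t+\eps},J^t_{\blk^c})$. Apply Lemma~\ref{lem:gradient} on
each clean block, given $J^t_{\blk^c}$. With \eqref{eq:spectrum}, \eqref{eq:gap} and
\eqref{eq:shallow}, this gives
$$\sum_{\blk\text{ clean for }f}\mathsf M_\blk(f)\le C\eps v .$$
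On blocks that are not clean for $f_1$, use
$\mathsf M_\blk(f_1)\le2\mathsf M_\blk(f_2)+2\,\EE\Var(f_1-f_2\mid J^t_{\blk^c})$. The last terms sum
to at most $C\eps v$, by the second bound in \eqref{eq:spectrum}. Hence
$\sum_\blk\mathsf M_\blk(f_1)\le C\eps v$.

\paragraph{(5) Assembling the blocks.}
Only blocks that contain an edge of $D^j$ affect $f_1$, and these lie in $D^{j+b}$. For each of them
draw independent uniform signs $\zeta^\blk$ on its vertices. Multiply the observations on each edge
$(u,u')\in\blk$ by $\zeta^\blk_u\zeta^\blk_{u'}$, and forget $\zeta$. This can only increase the mmse.
Each block now has its own independent uniform spins $X\zeta^\blk$. So the vectors $J^t_\blk$ are
independent given the modified observations. The Efron--Stein inequality, applied conditionally,
bounds the mmse by $\sum_\blk\mathsf M_\blk(f_1)$. This proves Claim~\ref{claim:estimable}, and with
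it the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{prop:criterion}}
We widen the gap, extract block spins, and synchronize them. Block spins for lattice synchronization
were also used by El Alaoui \cite{alaoui}. Constants in steps (1)--(4) are absolute.

\paragraph{(1) Widening the gap.}
Let $S=\{|x|\le20R,\ 0\le y-\lfloor sx\rfloor\le2R\}$. For $-15R\le a<b\le15R$ put
$$\delta(a,b)=1-q_t\big(F_s[-20R,a],F_s[b,20R];S\big).$$
The half-plane $P_s$ is invariant under translation by $(M,sM)$, and $M\le k$. So the hypothesis gives
$\delta(a,b)\le\delta_0(k/R)^2$ whenever $b-a\le k$. We claim that
\begin{equation}\label{eq:glue}
\delta(a,b')\le2\delta(a,b)+2\delta(a',b')\qquad\text{for }a<a'<b<b'.
\end{equation}
Take a replica on $S$ with $F_s[-20R,a]$ and $F_s[b',20R]$ wired. These two sets have different colors
with probability $\delta(a,b')/2$. By Lemma~\ref{lem:flip}, outside an event of probability
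$\delta(a,b)+\delta(a',b')$, the cluster of the first meets $F_s[b,20R]$ and the cluster of the second
meets $F_s[-20R,a']$. If the colors differ, this gives two disjoint paths whose ends alternate along
the outer face of $S$. That is impossible, which proves \eqref{eq:glue}.

With $a'=b-1$, inequality \eqref{eq:glue} doubles the admissible value of $b-a-1$ at the cost of a
factor $4$. Hence $\delta(-15R,15R)\le C\delta_0$. Put $n=3R$. By Lemma~\ref{lem:basic}(1), the value of
$q_t$ between the short sides of $[-5n,5n]\times[-n,n]$ is at least $1-C\delta_0$. Below,
\emph{typically} means with probability at least $1-C\delta_0$.

\paragraph{(2) Block spins.}
Let $T$ be the cross formed by this rectangle and its rotation by $\pi/2$. Call its left, right, top and
bottom ends $E_1,E_2,E_3,E_4$. Multiply the product of one spin from $E_1$ and one from $E_2$ by the
best guess of that product given $Y_T,[X_{E_1}],[X_{E_2}]$. This gives a sign
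$\Psi(X_{E_1},X_{E_2})$ that depends on $Y_T$, is odd in each argument, and typically equals $1$.

Let $X'$ be a replica on $T$ with nothing wired. By Lemma~\ref{lem:flip}, typically one cluster joins
$E_1$ to $E_2$ and one joins $E_3$ to $E_4$. They intersect, so they have a common color $\eta$. Flip the
clusters of color $-\eta$ that meet $E_2$. By planarity they miss $E_1$. On $E_2$ the flip replaces
$(X,X')$ by $(\eta X',\eta X)$. Since it preserves the law, typically
$$\Psi(X_{E_1},X'_{E_2})=\Psi(X'_{E_1},X_{E_2})=\eta .$$
The same holds for $E_3,E_4$. Now regard $X'$ as auxiliary randomness generated from $Y_T$. We have
found four odd functions $\Phi^{(i)}(X_{E_i})$, determined by $(Y_T,X')$, that typically all agree. Put
$\Phi_T=\Phi^{(1)}(X_{E_1})$.

\paragraph{(3) Neighboring block spins.}
Do this for all translates of $T$ by the square lattice generated by $(3n,3n)$ and $(3n,-3n)$. Let
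$T,T'$ be neighbors in this lattice. The ends $E_1,E_2$ of $T$ and the ends $E_3,E_4$ of $T'$ alternate
along the outer face of $T\cup T'$. Let $X''$ be a fresh replica on $T\cup T'$, and put
$\eta=\Phi_T(X)\Phi_T(X'')$.

Typically a cluster of $(X,X'')$ of color $\eta$ joins $E_1$ to $E_2$. To see this, fix
$\eta_0\in\{\pm1\}$ and flip the clusters of color $\eta_0$ that meet $E_1$. Then $X_{E_1}$ becomes
$-\eta_0X''_{E_1}$. Suppose that $\eta=\eta_0$ and that none of these clusters meets $E_2$. Then the flip
reverses $\Phi^{(1)}$ and preserves $\Phi^{(2)}$. These typically agree both before and after the flip,
so this event has probability at most $C\delta_0$.

In the same way, a cluster of color $\Phi_{T'}(X)\Phi_{T'}(X'')$ typically joins the ends $E_3,E_4$ of
$T'$. The two clusters intersect, so their colors agree. Thus $\Phi_T(X'')\Phi_{T'}(X'')$ is a guess of
$\Phi_T(X)\Phi_{T'}(X)$ that is computed from the observations and is typically correct.

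\paragraph{(4) A Peierls argument.}
The errors of these guesses have bounded range of dependence on the lattice of crosses. So any given
$\ell$ edges of that lattice contain at least $\ell/2$ errors with probability at most
$2^\ell(C\delta_0)^{c\ell}$. Fix two crosses $T_1,T_2$. In a large box of crosses around them, choose
signs $\hat\Phi_T$ that violate the fewest guesses.

Suppose that $\hat\Phi_{T_1}\hat\Phi_{T_2}\ne\Phi_{T_1}\Phi_{T_2}$. Then $\hat\Phi\Phi$ changes sign
across every edge of some minimal cut between $T_1$ and $T_2$. By the choice of $\hat\Phi$, at least
half of the guesses on this cut are errors. At most $C\ell3^\ell$ such cuts of length $\ell$ are dual
circuits. The others are dual paths that start and end on the boundary of the box, and their total
contribution tends to zero as the box grows. If $\delta_0$ is small, we therefore guess
$\Phi_{T_1}\Phi_{T_2}$ correctly with probability at least $3/4$.

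\paragraph{(5) Returning to single spins.}
Let $|u-v|>100n$, and put $A=u+\Lambda_{20n}$ and $B=v+\Lambda_{20n}$. Each of these boxes contains a
cross, and block spins are odd. So $\rho_t(A,B;D)\ge1/2$ for a large box $D$.

Choose $K_1$ so that, with probability at least $0.9$, the sum of $|J^t_e|$ over the edges leaving $A$
or $B$ is at most $K_1$. Let $\mathcal G$ be the event that all couplings inside $A$ and $B$ exceed
$K_2$. On both events, the Ising measure with couplings $J^t$ is constant on $A$ and on $B$ except with
probability $2^{|A|+1}e^{2K_1-2K_2}$. Choose $K_2$ to make this at most $0.05$. Then the values of $m$
for $(u,v)$ and for $(A,B)$ differ by at most $0.1$. The event $\mathcal G$ is independent of the latter
value and of the leaving edges. Hence $\rho_t(u,v;D)\ge0.3\,\PP(\mathcal G)$, a positive bound that does
not depend on $u,v$. For closer pairs use a shortest path. This is weak recovery. \qed

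\appendix

\section{Two inequalities for planar Ising models}
Consider a zero-field Ising model with arbitrary real couplings on a finite planar graph. We use the
formula of Groeneveld, Boel and Kasteleyn \cite{gbk}, also stated in \cite[Theorem~1.1]{adtw}. If
$v_1,\dots,v_{2p}$ lie in cyclic order on the outer face, then
\begin{equation}\label{eq:pf}
\langle\sigma_{v_1}\cdots\sigma_{v_{2p}}\rangle=\Pf\big(\langle\sigma_{v_i}\sigma_{v_j}\rangle\big)_{i<j}.
\end{equation}
Cyclically consecutive points may coincide: attach a pendant vertex and let its coupling tend to
infinity.

Let $V$ be a list of outer vertices in cyclic order. For a function $\phi$ on $\{\pm1\}^V$ put
$\hat\phi(S)=\sum_\sigma\phi(\sigma)\prod_{v\in S}\sigma_v$. Let $\mathsf T_v$ reverse the argument
$\sigma_v$, and define the Jordan--Wigner operators
$$c_v=\sigma_v\Big(\prod_{u<v}\mathsf T_u\Big)\frac{1+\mathsf T_v}{2}.$$
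Each $c_v$ is a contraction of $\ell^1$. On Fourier coefficients it acts as exterior multiplication:
$$\widehat{c_v\phi}(S)=\mathbf 1_{v\in S}\,(-1)^{|\{u\in S:u<v\}|}\,\hat\phi(S\setminus v).$$
We write $\mu_V$ for the marginal of the Ising measure on $V$.

\subsection{Two boundary arcs}
\begin{lemma}\label{lem:arcs}
If $A$ and $B$ lie on disjoint arcs of the outer face of a planar graph $D$, then
$$\|\mu_{A\cup B}-\mu_A\otimes\mu_B\|_1\le2\sum_{a\in A,\,b\in B}|\langle\sigma_a\sigma_b\rangle|.$$
Consequently $\rho_t(A,B;D)\le2\sum_{a,b}\rho_t(a,b;D)$.
\end{lemma}
\begin{proof}
Let $V$ list $A$ and then $B$. Formula \eqref{eq:pf} says that $\mu_V$ is obtained by applying
$\exp\big(\sum_{u<v}\langle\sigma_u\sigma_v\rangle c_uc_v\big)$ to the uniform distribution. Omitting
the terms with $u\in A$ and $v\in B$ gives $\mu_A\otimes\mu_B$. The operators $c_uc_v$ commute, so
$$\mu_V=\exp\Big(\sum_{a,b}\langle\sigma_a\sigma_b\rangle c_ac_b\Big)(\mu_A\otimes\mu_B).$$
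With $s=\sum_{a,b}|\langle\sigma_a\sigma_b\rangle|$, the distance is at most $\min(2,e^s-1)\le2s$. For
the second assertion, take $\mu$ to be the posterior. Then
$\rho_t(A,B;D)=\frac12\EE\|\mu_V-\prod_{b\in B}\mathsf T_b\,\mu_V\|_1$, and $\mu_A\otimes\mu_B$ is
invariant under $\prod_{b\in B}\mathsf T_b$.
\end{proof}

\subsection{An interior spin and the whole boundary}
The next lemma plays the role that Simon's inequality \cite{simon} plays for ferromagnets. Its proof
uses the order--disorder construction of Kadanoff and Ceva \cite{kc}.

\begin{lemma}\label{lem:simon}
For $n\ge2$ we have
$\rho_t(0,\partial\Lambda_n;\Lambda_n)\le\sum_{v\in\partial\Lambda_n}\rho_t(0,v;\Lambda_n)$.
\end{lemma}
\begin{proof}
Fix real couplings on $\Lambda_n$. Remove the edges $e_i$ from $(i,0)$ to $(i,-1)$ for $1\le i\le n$.
This puts the origin on the outer face. We restore $e_1,\dots,e_n$ in this order. Let $V_i$ list the
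outer vertices from $(i,0)$ along the slit, around the box, and back to $(i,-1)$. Thus
$V_n=\partial\Lambda_n$.

For the current graph and list $V$, define two functions of $\sigma_V$. Let $\nu$ be the sum, over the
other spins, of $\sigma_0$ times the Boltzmann weight. Let $\mu^*$ be the sum of the Boltzmann weights
with the couplings of the restored edges reversed. We show by induction that $\nu$ lies in the span of
$\{c_v\mu^*:v\in V\}$. At the start, with $V=V_1$, this is the expansion of \eqref{eq:pf} along the row
of the origin.

Now restore $e_i$, with coupling $J$. It joins the first and last vertices $u,u'$ of $V_i$. Let
$\mathsf E$ be multiplication by $e^{J\sigma_u\sigma_{u'}}$. Then $\nu$ becomes $\mathsf E\nu$ and
$\mu^*$ becomes $\mathsf E^{-1}\mu^*$. For $v\ne u,u'$ we have $\mathsf Ec_v\mathsf E=c_v$. On even
functions, $c_v=\frac12\sigma_v(1+\mathsf T_v)$ for $v\in\{u,u'\}$. For these two vertices,
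$\mathsf Ec_v\mathsf E-c_v$ is therefore multiplication by a linear combination of $\sigma_u$ and
$\sigma_{u'}$. In the new graph, $\sigma_u\mu^*$ and $\sigma_{u'}\mu^*$ lie in the span of the
$c_v\mu^*$, again by row expansion of \eqref{eq:pf}. So the property persists. Summing out $u,u'$ to
pass to $V_{i+1}$ only discards the Fourier coefficients that contain them, so it also preserves the
property.

At the end, divide $\nu$ and $\mu^*$ by their respective partition functions. The Fourier coefficients
at singletons identify the linear combination:
$\nu=\sum_{v\in\partial\Lambda_n}\langle\sigma_0\sigma_v\rangle\,c_v\mu^*$. Since $\mu^*$ is a
probability distribution,
$$\big\langle\,|\langle\sigma_0\mid\sigma_{\partial\Lambda_n}\rangle|\,\big\rangle=\|\nu\|_1
\le\sum_{v\in\partial\Lambda_n}|\langle\sigma_0\sigma_v\rangle|.$$
Apply this to the posterior and take expectations.
\end{proof}

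\section{Gaussian inequalities}
We use the following standard facts. Here $\gamma$ is a Gaussian measure on $\mathbb R^d$ with
covariance $t\,\mathrm{Id}$ and any mean, and $\phi$ is smooth with bounded gradient.
\begin{itemize}
\item[(G1)] If a probability density $e^{-V}$ satisfies $\nabla^2V\succeq\Sigma^{-1}$ for a positive
definite matrix $\Sigma$, then $\Var\phi\le\EE[\nabla\phi^{\mathsf T}\Sigma\nabla\phi]$ \cite{bl}.
\item[(G2)] Every probability measure $\nu$ has a coupling with $\gamma$ whose mean square distance is
at most $2tD_{\mathrm{KL}}(\nu\|\gamma)$ \cite{talagrand}.
\item[(G3)] A polynomial $h$ of degree at most $K$ in jointly Gaussian variables satisfies
$\|h\|_4\le3^{K/2}\|h\|_2$ \cite{janson}.
\item[(G4)] Under $\gamma$ we have $\EE|\phi-\EE\phi|\le\sqrt{\pi t/2}\;\EE|\nabla\phi|$ \cite{pisier}.
\item[(G5)] Let $s<t$, and let a function of $J^s$ have orthonormal Hermite coefficients $a_\alpha$. Its
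conditional expectation given $J^t$ has coefficients $(s/t)^{|\alpha|/2}a_\alpha$ in the Hermite basis
of $J^t$. This is Mehler's formula \cite{janson}.
\end{itemize}

\end{document}
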